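\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\KW}{\mathbf{KW}}
\newcommand{\e}{\mathsf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1:}}

\title{The KW Equations and the Vertex Model\\ for the Jones Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Witten has conjectured that the Jones polynomial of a link counts solutions of the KW equations on a half-space. Gaiotto and Witten predicted that, once the gauge symmetry is broken at infinity, the solutions correspond to the states of a vertex model. We prove that the predicted solutions exist, for every link. Given a braid, we place its closure in the boundary of the flat half-space so that each state is realized by an unobstructed solution, whose instanton number is the power of $q$ in the weight of that state. In particular, each coefficient of the Jones polynomial bounds from below the number of solutions with the corresponding instanton number. The main step is to reduce the equations at a crossing to the gradient flow of the superpotential $w+1/w$, whose two flow lines give the two terms in the off-diagonal entry of the $R$-matrix. We do not prove that there are no other solutions, and we do not compute signs.
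\end{abstract}

\section{Introduction}

The Kapustin--Witten (KW) equations for a connection $A$ and an adjoint-valued one-form $\phi$ are
\begin{equation}\label{KW}
F_A-\phi\wedge\phi+\star\, d_A\phi=0,\qquad d_A\star\phi=0 .
\end{equation}
We write $\Psi=(A,\phi)$, take the gauge group to be $\mathrm{SO}(3)$, and work on the flat half-space $\R^4_+$ with coordinates $(s,x_1,x_2,y)$, $y>0$. A link $K$ in the boundary $\R^3$ enters through the boundary condition of \cite{W,MW}. Away from $K$ the model is the Nahm pole $\phi=(t_s\,ds+t_1dx_1+t_2dx_2)/y$, where $[t_s,t_1]=t_2$ and cyclically. Along $K$ it is Witten's solution of weight one, recalled in Section 2. As in \cite{MW}, a solution must differ from the model locally by $O(y^{-1+\delta})$ for some $\delta>0$. At infinity we require that $\min(y,1)|\Psi-\Psi_{\rm vac}|\to0$ in some gauge, where $\Psi_{\rm vac}$ is the symmetry breaking vacuum
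\begin{equation}\label{vac}
A=0,\qquad \phi=\coth y\;t_1\,dx_1+\frac{t_2\,dx_2+t_s\,ds}{\sinh y}.
\end{equation}
Every nonzero symmetry breaking parameter can be brought to this one by a rotation and a dilation.

Witten's conjecture \cite{W}, in the form studied by Gaiotto and Witten \cite{GW}, is that the coefficient of $q^k$ in the Jones polynomial of $K$ is a signed count of the solutions with instanton number $k$. Mazzeo and Witten \cite{MW} showed that the boundary value problem is elliptic. The purpose of this paper is to produce the solutions that the conjecture calls for.

The analysis of \cite{GW} suggests that these are labeled by the states of the following vertex model. Fix a braid word. A \emph{state} assigns a sign to each edge of the closed braid diagram, and chooses at each crossing one of the weights allowed by this table. The signs on the incoming and outgoing edges are read from left to right.
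\[
\begin{array}{c|cccc}
 & (\pm\pm)\to(\pm\pm) & (\pm\mp)\to(\mp\pm) & (+-)\to(+-) & (-+)\to(-+)\\ \hline
\text{positive crossing} & 1 & q^{1/2} & 1\ \text{ or }-q & \text{none}\\
\text{negative crossing} & 1 & q^{-1/2} & \text{none} & 1\ \text{ or }-q^{-1}
\end{array}
\]
Let $m$ be the sum of the signs on a cross-section of the braid. The weight of the state $\mathfrak s$ is $q^{m/2}$ times the product of the chosen weights, and we write it as $\pm q^{N(\mathfrak s)}$. By \cite{Tu},
\begin{equation}\label{sum}
\sum_{\mathfrak s}\pm q^{N(\mathfrak s)}=q^{-\mathrm{wr}/2}J(q).
\end{equation}
Here $\mathrm{wr}$ is the writhe and $J=\sum a_kq^k$ is the Jones polynomial of the closure, normalized so that the unknot has $J=q^{1/2}+q^{-1/2}$ and $q^{-1}J_+-qJ_-=(q^{-1/2}-q^{1/2})J_0$.

\begin{theorem}\label{main}
For every braid word there are a smooth link $K\subset\R^3$, isotopic to its closure, and a solution $\Psi_{\mathfrak s}$ of \eqref{KW} for each state $\mathfrak s$, satisfying the boundary conditions above, such that:
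\begin{enumerate}
\item[(i)] different states give gauge-inequivalent solutions;
\item[(ii)] the gauge-fixed linearization at $\Psi_{\mathfrak s}$ is surjective onto $L^2$;
\item[(iii)] the instanton number of $\Psi_{\mathfrak s}$ is $N(\mathfrak s)$ plus a constant that does not depend on $\mathfrak s$.
\end{enumerate}
\end{theorem}

The instanton number is only defined up to an additive constant, which depends on a framing of $K$. Fix the constant in (iii) to be $\mathrm{wr}/2$. Since every link is a closed braid, it follows that \emph{every link has a position in which, for all $k$, there are at least $|a_k|$ unobstructed solutions of instanton number $k$}. The number of solutions that we construct with instanton number $k$ is congruent to $a_k$ modulo $2$.

This is the existence half of the conjecture, for links in a special position. We do not show that the $\Psi_{\mathfrak s}$ are the only solutions. Nor do we identify the signs in \eqref{sum} with those given by the determinant line.

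The picture behind the theorem is due to Gaiotto and Witten \cite{GW}: one breaks the symmetry, stretches the link, follows static solutions along it, and allows solitons at the crossings. Their derivation uses a finite-dimensional effective model, mostly for a deformation of \eqref{KW}; the solitons of that model are studied further in \cite{GM}. Rigorous work has concentrated on static solutions, that is, on parallel straight strands. He and Mazzeo \cite{HM1,HM2} introduced the Hermitian metric method that we use, and Sun \cite{S} treated symmetry breaking in the direction of the strands. Taubes \cite{T2} discovered the solution that we call the bubble, and remarked that its role in Witten's program was unclear. Dimakis \cite{Di} classified the static solutions with nilpotent Higgs field, and announced a construction for braiding strands of total charge zero. Adiabatic braids are also discussed by Bleher \cite{Bl}.

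The bubble turns out to be what produces the $R$-matrix. When two strands of opposite sign come close, a bubble forms around them. Its modulus $w\in\C^*$ varies slowly along the strands, according to the gradient flow of $w+1/w$. The two critical points are the two ways of assigning the signs, and the two flow lines between them are the two choices in the last columns of the table. Gluing with a slowly varying modulus is familiar from higher-dimensional gauge theory \cite{Br,Wa}. To find the superpotential, we use a family of configurations that satisfy the moment map equation exactly and violate the complex equations by an explicit amount.

There are two other difficulties. The vacuum has a massless abelian sector, so the linearized operator has no spectral gap, and a braid of nonzero charge has a long-range field. We also need to compute instanton numbers, which we do by expressing them as Hopf invariants.

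Sections 2 and 3 construct static solutions with the estimates that we need, and Section 4 contains the linear theory. Crossings are treated in Section 5. Parts (i) and (ii) of the theorem are proved in Section 6, and part (iii) in Section 7.

\section{The Model Solutions}

Put $z=x_1+ix_2$ and
\[
\D_0=\nabla_s+i\phi_y,\quad \D_1=\nabla_1+i\nabla_2,\quad \D_2=\nabla_y-i\phi_s,\quad \D_3=\varphi=\phi_1-i\phi_2 .
\]
A bar replaces $i$ by $-i$ in these formulas. Let $E_j=[\D_k,\D_l]$, where $(jkl)$ is a cyclic permutation of $(123)$. The KW equations are equivalent to
\begin{equation}\label{cx}
E_j+i[\bar\D_0,\bar\D_j]=0,\qquad M:=-\tfrac12\sum_{j=0}^3[\D_j,\bar\D_j]=0 .
\end{equation}
We denote the left sides collectively by $\KW(\Psi)$.

A \emph{slice configuration} is independent of $s$ and has $A_s=\phi_y=0$. It lives on $\R^3_+$, whose points we write as $x=(z,y)$. It is a \emph{static solution} if $E=M=0$. The operators $(2\partial_{\bar z},\partial_y,\varphi(z))$ on the trivial bundle $\C^2$ commute if $\varphi$ is holomorphic. Together with a Hermitian metric $H$ they define a slice configuration with $E=0$, and $M=0$ becomes an equation for $H$. Since the group is $\mathrm{SO}(3)$, frames and metrics matter only up to scalars.

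By \emph{data} we mean a traceless entire matrix $\varphi$ with $\varphi^2=c^2$ constant, and a holomorphic line subbundle $L\subset\C^2$. The metric will be chosen so that $L$ consists of the sections that decay as $y\to0$. In a frame $(v_1,v_2)$ with $L=\C v_1$, write
\[
\varphi=\begin{pmatrix}\alpha&\gamma\\ \beta&-\alpha\end{pmatrix}=\alpha\e_0+\gamma\e_++\beta\e_- .
\]
The zeros $z_a$ of $\beta$ are the \emph{knots}, and their orders are the weights. Away from them there is a \emph{canonical frame} $(v_1,\varphi v_1)$, in which $\varphi=\e_-+c^2\e_+$.

Witten's homogeneous solution $\Psi^r$ of weight $r$ has $\varphi=z^r\e_-$ and
\[
H_r=\mathrm{diag}(a_r,a_r^{-1}),\qquad a_r=\frac{(|x|+y)^{r+1}-(|x|-y)^{r+1}}{2(r+1)} .
\]
Thus $\Psi^0$ is the Nahm pole and $\Psi^1$ is the model along $K$. The vacuum \eqref{vac} has $c=i/2$, and its metric in the canonical frame is $\mathrm{diag}(a,a^{-1})$ with $a=2\tanh(y/2)$. After a dilation by $\ell$ it has $c=i/2\ell$.

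We use three kinds of data. \emph{Symmetry breaking data} are $\varphi=c\,\e_0$, $L=[P:Q]$, where $c=i/2\ell$ and $P,Q$ are coprime monic polynomials with zeros of order at most two. The knots are the zeros of $PQ$. At each of them $\varphi$ acts on $L$ by $\epsilon_ac$, and $\epsilon_a=\pm1$ is the \emph{sign} of the knot. The other two kinds belong to the family
\begin{equation}\label{fam}
\varphi_{w,\lambda}=\begin{pmatrix}wz&-w^2\\ z^2-\lambda&-wz\end{pmatrix},\qquad L=\C v_1,\qquad c^2=w^2\lambda .
\end{equation}
The \emph{pair} has $w=0$ and $\lambda\neq0$. It has two knots of weight one and resembles $\Psi^2$ from far away \cite{HM1}. The \emph{bubble} has $\lambda=0$ and $w\ne0$. It has one knot of weight two and resembles $\Psi^0$ from far away \cite{T2,Di}. For these two we put $\ell=\infty$.

Throughout, $\rho$ is the distance to the knots, or $|x|$ if there are none, and
\[
\hat y=\min(y,\ell),\qquad \hat\rho=\min(\rho,\ell).
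\]
For a field, $\zeta=O(f)$ means that $|\nabla^j\zeta|\le C_jf\hat y^{-j}$ for all $j$. Derivatives parallel to the boundary are denoted by $\nabla'$. A norm without a subscript is an $L^2$ norm.

\section{Static Solutions}

\subsection{Approximate metrics}\label{approx}

Suppose that on some region the data, in a suitable frame, are close to those of $\Psi^r$. Let $g$ take the canonical frame of the model to that of the data. We \emph{transplant} the model by setting $H=H_r$ for $y\ge\rho/2$ and $H=g_*H_r$ for $y\le\rho/4$, and interpolating in between. Suppose that $\rho|\varphi-z^r\e_-|$ (for $y\ge\rho/4$), $|g-1|$ (in the overlap) and $|c|^2\rho^2$ are all $O(b)$, with norms taken in $H_r$. Near the boundary, in canonical frames, the two Higgs fields differ only by $c^2\e_+$, whose norm is comparable to $|c|^2y$. The resulting configuration $\Psi_0$ therefore satisfies
\begin{equation}\label{transplant}
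\Psi_0=\Psi^r+O(by/\rho^2),\qquad M(\Psi_0)=O(b/\rho^2).
\end{equation}
This applies in three situations.
\begin{itemize}
\item Near a knot of weight $r$, choose the frame so that $\beta=(z-z_a)^r$. Then $b=\rho$.
\item For $|\lambda|\ll\rho^2\ll|w|^{-1}$, compare \eqref{fam} with $\Psi^2$. Then $b=|\lambda|\rho^{-2}+|w|\rho^2$.
\item For $|w|^{-1}\ll\rho^2\ll|c|^{-2}$, write \eqref{fam} in the frame $b_1=-v_2/w$, $b_2=\varphi b_1$, and compare with $\Psi^0$. Here $v_1=(z+\varphi/w)b_1$, so $g=1+\varphi/wz$ and $b=|w|^{-1}\rho^{-2}+|c|^2\rho^2$.
\end{itemize}

Symmetry breaking data need a different construction at infinity. Take $\ell=1$, write the vacuum in the frame where $\varphi=c\,\e_0$ and $L=[1:1]$, and push its metric forward by
\begin{equation}\label{farmetric}
\mathrm{diag}(Pe^{u},Qe^{-u}),\qquad 2u=-\sum_a\epsilon_a\operatorname{arsinh}\frac{\tilde y}{|z-z_a|},\qquad \tilde y=y-\tanh y .
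\end{equation}
Knots are counted with their weights. Cut off the off-diagonal entries, which are $O(e^{-y})$, across the cone $y\approx|z|$. The result is smooth above the knots, because
\[
|P/Q|\,e^{2u}=\prod_a\Bigl(\tilde y+\sqrt{\tilde y^2+|z-z_a|^2}\Bigr)^{-\epsilon_a}.
\]

Below the cone, we have changed $\D_1$ and $\D_2$ of the vacuum by derivatives of $u$ times $\varphi/c$. The Hermitian part of $\varphi/c$ is $\coth y$ times a constant matrix. The part of $M$ linear in $u$ is therefore proportional to
\[
\tanh y\,\partial_y(\coth^2y\,\partial_yu)+\coth y\,\Delta_zu=(\tanh^3y-\coth y)\,\partial_{\tilde y}^2u ,
\]
since $u$ is harmonic in $(z,\tilde y)$. Here $\partial^2_{\tilde y}u=O(\tilde y\rho^{-3})$. The quadratic part is bounded by $|\nabla u|^2|[\varphi,\bar\varphi]|$. Hence $M(\Psi_0)=O(e^{-y/2}\rho^{-2})$.

An \emph{approximate metric} for any of our data is one given by these constructions near the knots and at infinity. On the remaining compact region it is any smooth metric which, in the canonical frame, is $\mathrm{diag}(y,y^{-1})$ up to a relative error $O(y^2)$. The distance between two approximate metrics for the same data tends to zero at the boundary and at infinity.

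To record the errors, fix $\theta<1$ close to $1$; it may be decreased slightly finitely many times. For $0<r\le\ell$ and a small fixed $\delta$, let
\begin{gather*}
V_r=r^{1+\theta}\Bigl(y^\theta(r^2+|x|^2)^{-\theta-1/2}+\delta\,(\ell^2+|x|^2)^{-(1+\theta)/2}(1-e^{-y/2\ell})^\theta\Bigr),\\
\omega^2=e^{-y/2\ell}\hat y^{-2}+(\ell+|x|)^{-2},\qquad V^\sharp=V\min(1,y/\hat\rho)^{3/4}.
\end{gather*}
The second term of $V_r$ is absent if $\ell=\infty$. The first term $v$ satisfies $-\Delta v\ge\theta(1-\theta)v/y^2$. This absorbs the contribution in which $\Delta$ falls on the radial factor of the second term. The other contributions are positive, and give
\begin{equation}\label{barrier}
-\Delta V_r\gtrsim\omega^2V_r .
\end{equation}
We use $V_r$ only when $\rho\lesssim r+|x|$. The estimates above imply that $M(\Psi_0)=O(\omega^2V_1^\sharp)$.

When the data depend on parameters, we keep the knots fixed by diffeomorphisms that preserve $y$, are translations near each knot, and are the identity outside a compact set. We identify the bundles unitarily so that the models match. The parameter derivatives of $\Psi_0$ and $M(\Psi_0)$ are then $O(V_1^\sharp/\hat y)$ and $O(\omega^2V_1^\sharp)$. Indeed, they obey the same bounds as the error terms in \eqref{transplant}, and differentiating \eqref{farmetric} in $z_a$ gains a factor $\rho^{-1}$.

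\subsection{The moment map}

A Hermitian endomorphism $h$ acts on slice configurations by $\D_j\mapsto e^h\D_je^{-h}$. We do not assume $E=0$ in the next lemma.

\begin{lemma}\label{moment}
Let $\Psi_0$ be a slice configuration with $\phi=O(\hat y^{-1})$ and $F=O(\hat y^{-2})$, which approaches the Nahm pole uniformly as $y/\hat\rho\to0$. Let $V$ be a sum of at most three functions $V_r$, and suppose that $M(\Psi_0)=O(\omega^2V^\sharp)$. There is a unique $h$, tending to zero at the boundary and at infinity, for which $\Psi=e^h\Psi_0$ has $M(\Psi)=0$. It satisfies
\[
h=O(V^\sharp),\qquad \Psi-\Psi_0=O(V^\sharp/\hat y).
\]
Suppose also that $\Psi_0$ depends smoothly on parameters. Assume that each parameter has a scale $r$, such that all derivatives of $\Psi_0$ and $M(\Psi_0)$ involving it are $O(V_r^\sharp/\hat y)$ and $O(\omega^2V^\sharp_r)$. Then the corresponding derivatives of $h$, up to any fixed order, are $O(V_r^\sharp)$. All constants depend only on those in the hypotheses.
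\end{lemma}

\pf Let $\Delta_\Psi=\nabla^*\nabla-\sum[\phi_j,[\phi_j,\cdot\,]]$. Along $\Psi_t=e^{th}\Psi_0$ we have $\frac d{dt}M=\Delta_{\Psi_t}h$. Pairing with $h$, integrating in $t$ and using Kato's inequality gives
\begin{equation}\label{kato}
-\Delta|h|+|h|^{-1}\int_0^1|[\phi_t,h]|^2\,dt\le|M(\Psi_1)-M(\Psi_0)| .
\end{equation}
This proves uniqueness.

A slice configuration is a translation-invariant connection on a domain in $\C^3$, and $M=0$ is the Hermitian--Einstein equation. We use two standard facts about it, as in \cite{HM2}. The Dirichlet problem on a bounded smooth domain is solvable \cite{Do}, and a bound for $|h|$ gives interior bounds for all derivatives \cite{BS}. These rest on \eqref{kato} and on the leading terms of the equation. They do not need $E=0$: in a local frame, non-integrability only adds terms of lower order, which disappear when one rescales to estimate the gradient.

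Solve with $h=0$ on the boundaries of an exhaustion. By \eqref{barrier} and \eqref{kato}, $|h|\lesssim V$. We can therefore pass to the limit, and $h=O(V)$.

To improve this, take a small boundary box centered at $(z_0,0)$ and rescale so that $\hat\rho=1$. There $V\approx by^\theta$ for a constant $b$, and $|[\phi_t,h]|^2\ge\frac32y^{-2}|h|^2$. The function $y^{\theta+3/4}+|z-z_0|^2y^\theta$ is mapped by $-\Delta+\frac32y^{-2}$ to at least a positive multiple of $y^{\theta-5/4}$. A multiple of it is thus a barrier, and at $z=z_0$ we get $|h|\lesssim by^{\theta+3/4}$. Hence $h=O(V^\sharp)$. The same barriers solve $\Delta_\Psi\chi=O(\omega^2V_r^\sharp)$ with $\chi=O(V_r^\sharp)$.

Differentiating the equation formally in the parameters gives linear equations of this last form. Their right sides consist of derivatives of $M(\Psi_0)$ and of products bounded by $V_r^\sharp\hat y^{-2}\min(1,\ell/|x|)^{1+\theta}$. These are $O(\omega^2V_r^\sharp)$ once $\theta$ is replaced by $2\theta-1$. Solving successively gives Taylor polynomials, and \eqref{kato} shows that they approximate the true solution to the corresponding order, uniformly in the parameters. \qed

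Each of our data thus determines a static solution, depending smoothly on parameters. Where $\rho\lesssim\ell$, it satisfies
\begin{equation}\label{horiz}
|F|+|\nabla'\phi|\lesssim\rho^{-2}(y/\rho)^{\theta-5/4}.
\end{equation}
The last exponent exceeds $-1/2$, so this is square integrable up to the boundary away from the knots.

\subsection{Moving strands}\label{moving}

A family of slice configurations depending on $s$ gives a configuration on $\R^4_+$. If the knots move, it must be corrected so that $\Psi^1$ appears in the planes normal to the strands. The following operation does this, and will also be used to close up a braid.

Let $G$ be a diffeomorphism preserving $y$, and let $R$ be a function with values in the rotations of $\R^3$, with $|\nabla R|\lesssim\rho^{-1}$. Where $\rho\lesssim\ell$, extend the residue of the Nahm pole to a bounded map $\mathsf n$ from $\R^3=\mathfrak{so}(3)$ to the adjoint bundle, such that $\nabla\mathsf n$ and $\phi-\mathsf n/y$ are $O(\rho^{-1})$. Put
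\[
\Psi'=G_*\bigl(A\pm\mathsf n(R^{-1}dR),\,R\phi\bigr),
\]
with the sign for which the Nahm pole is preserved.

Let $X_\mu$ be a frame, and let $\KW^X$ be the expression $\KW$ with $\partial_\mu$ replaced by $X_\mu$. Set $Y_\mu=G_*^{-1}(R\partial_\mu)-X_\mu$, and write $\nabla_Y\Psi=(\iota_YF,\nabla_Y\phi)$. Then
\begin{equation}\label{transport}
|\KW(\Psi')-\KW^X(\Psi)|\lesssim\sum_\mu|\nabla_{Y_\mu}\Psi|+|\nabla R|/\rho .
\end{equation}
Indeed, the curvature changes by $O(|\nabla R||\nabla\mathsf n|+|\nabla R|^2)$. In $\nabla\phi$, the terms of order $1/y$ coming from $dR$ and from the change in $A$ cancel.

Suppose the knots have separation at least $r$, speed $O(\delta)$ and acceleration $O(\delta/r)$, with $\delta$ small. Let $X_s$ be $\partial_s$ plus the velocity field of the diffeomorphisms that follow the knots, and let the other $X_\mu$ be the coordinate fields. With the connection in the direction $X_s$ given by our identification of the bundles, $\nabla_{X_s}\Psi$ is the parameter derivative. Near a strand let $G$ map each slice isometrically to the normal plane, with rotation part $R$, and cut $G$ and $R$ off to the identity at distance comparable to $r$. Then $Y_\mu=O(\delta)X_s+O(\delta\rho/r)$ is parallel to the boundary, and $|\nabla R|\lesssim\delta/r$. By \eqref{horiz}, the $L^2$ norm of \eqref{transport} on each slice is at most a constant times
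\begin{equation}\label{tilt}
\delta r^{-1/2}+\delta\|\nabla_{X_s}\Psi\| .
\end{equation}
We always make this correction when we regard a family as a four-dimensional configuration.

\section{The Linearized KW Operator}

\subsection{Coercivity}\label{coer}

Let $\LL$ be the linearization of $\KW$ together with the gauge condition of \cite{MW}, which says that a variation is orthogonal to the gauge orbit. To solve the KW equations near $\Psi$ it suffices to solve
\begin{equation}\label{nonlin}
\KW(\Psi)+\LL\xi+\mathcal Q(\xi)=0,
\end{equation}
where $\mathcal Q$ is an algebraic quadratic expression in commutators.

When $\phi_y=0$, the target can be identified with the source so that
\[
\LL=\sum_\mu\gamma_\mu\nabla_\mu+\sum_j\gamma_j'[\phi_j,\cdot\,],
\]
with seven anticommuting orthogonal complex structures on $\R^8$; see \cite{T1}. This operator is symmetric, and the gauge condition is the component paired with the variation of $\phi_y$. At a slice configuration $\LL=\gamma_s\partial_s+D$, and
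\begin{equation}\label{split}
\|\LL\xi\|^2=\|\partial_s\xi\|^2+\|D\xi\|^2 .
\end{equation}
If $D_y$ is the part of $\LL$ without the derivatives $\nabla'$, then
\begin{equation}\label{weitz}
\|\LL\xi\|^2=\|\nabla'\xi\|^2+\|D_y\xi\|^2+\langle\xi,\mathcal R\xi\rangle,
\end{equation}
where $\mathcal R$ acts by commutators with $F$ and $\nabla'\phi$. At the Nahm pole $D_y$ has indicial roots $\pm1,\pm2$, so that $\|D_y\xi\|\ge\|\partial_y\xi\|\ge\frac12\|\xi/y\|$. Localizing at the scale $\hat\rho$ gives, for all our configurations,
\begin{equation}\label{ell}
\|\nabla\xi\|+\|\xi/\hat y\|\lesssim\|\LL\xi\|+\|\xi/\hat\rho\| .
\end{equation}

Put $\|\xi\|_*=\|\xi/\rho\|+\|\xi\|_{L^4}$, and let $\HH$ be the completion of the compactly supported smooth fields in the norm $\|\LL\xi\|+\|\xi\|_*$. We call $\LL$ \emph{coercive} if $\|\xi\|_*\le C\|\LL\xi\|$. For $D$ on $\R^3_+$ we make the same definitions with $L^6$ in place of $L^4$. If $D$ is coercive then so is $\LL$, by \eqref{split} and the Sobolev inequality $\|\xi\|_{L^4}\lesssim\|\partial_s\xi\|+\|\xi\|_{L^2_sL^6_x}$.

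We take one result from \cite{MW}. At the homogeneous solutions $\Psi^r$ there are no indicial roots at the knot in the interval $(-2,0)$; consequently $D$ and $\LL$ are coercive and essentially self-adjoint there. See Propositions 4.3 and 9.2 of \cite{MW}, and also \cite[Theorem II.1]{T1}. We use this through three remarks.

\step{Perturbation} Coercivity, and the existence of a right inverse, survive a change of $\Psi$ by a term $\zeta$ with $\sup\rho|\zeta|$ or $\|\zeta\|_{L^4}$ small. By \eqref{ell}, they also survive the operation of Section \ref{moving} when $G$ and $R$ are close to a rigid motion.

\step{Patching} If $\sum\kappa_j^2=1$ and $\sum|\nabla\kappa_j|^2\le\delta^2\rho^{-2}$, then
\[
\|\xi\|_*^2\lesssim\sum\|\kappa_j\xi\|_*^2,\qquad \sum\|\LL(\kappa_j\xi)\|^2\le\|\LL\xi\|^2+\delta^2\|\xi/\rho\|^2 .
\]
For small $\delta$, uniform coercivity on the supports of the $\kappa_j$ therefore implies coercivity. Such partitions are obtained from logarithmic cutoffs in $\rho$, and from cutoffs in $s$ on intervals much longer than the values of $\rho$ concerned.

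\step{Regularity} Near each boundary point our operators, and their adjoints, are small relatively bounded perturbations of a model. Hence if $\eta$ and $\LL\eta$ are in $L^2$, then $\eta$ is locally in $\HH$. If $\LL$ is coercive outside a bounded set, cutting off at infinity shows that $\eta\in\HH$. In particular, a symmetric coercive operator is an isomorphism $\HH\to L^2$.

\subsection{The nullspace}

\begin{prop}\label{kernel}
For symmetry breaking data and for the pair, $D$ has no nullspace in $\HH$. For the bubble the nullspace is a complex line $\C k$, with $k=O(V_1^\sharp/y)$. The variation of the bubble in the direction $\dot w$ is $\dot wk$ plus an infinitesimal gauge transformation.
\end{prop}

\pf Let $D\xi=0$, and let $\xi_j$ be the variation of $\D_j$. By interior estimates, $\hat y^{1/2}|\xi|$ is bounded and tends to zero at infinity. Apply $\D_j$ to the linearization of the first equation in \eqref{cx} and sum over $j$. This gives $\Delta_\Psi\xi_0=0$. Extended by zero, $|\xi_0|$ is then a subharmonic function in $L^6(\R^3)$, so it vanishes. What remains is
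\[
\D_k\xi_l=\D_l\xi_k,\qquad \sum\bar\D_j\xi_j=0 .
\]
The first equations give a smooth $\chi$ and an entire matrix $\psi(z)$ such that
\[
\xi_1=2\partial_{\bar z}\chi,\qquad\xi_2=\partial_y\chi,\qquad\xi_3=[\varphi,\chi]+\psi .
\]

\step{Boundary values} Use a frame with $L=\C v_1$, and denote components along $\e_0,\e_\pm$ by superscripts. Let $B=\prod|x-z_a|$. On bounded sets the metric is comparable to a diagonal one with $|\e_+|=|\e_-|^{-1}=yB$; for the pair this holds globally. Thus $\xi^-=O(y^{1/2}B)$ and $\xi^0=O(y^{-1/2})$, so $\chi^-$ and $\chi^0$ have continuous boundary values. These are holomorphic, since $\xi_1/y$ is locally in $L^2$. Subtracting them, and changing $\psi$ accordingly, we arrange that $|\chi^-|\lesssim y^{3/2}B$ and $|\chi^0|\lesssim y^{1/2}$.

Letting $y\to0$ in $\xi_3^-=2\beta\chi^0-2\alpha\chi^-+\psi^-$ gives $\psi^-=0$. The function
\[
\tr(\varphi\xi_3)=2\alpha\psi^0+\beta\psi^+
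\]
is independent of $y$ and tends to zero as $y\to\infty$, so it vanishes.

\step{If $\beta$ divides $\psi^0$, then $\xi=0$} In this case $\psi=[\varphi,-\psi^0\e_+/\beta]$, so we may absorb $\psi$ in $\chi$. Then $\xi_j=\D_j\chi$ and $\Delta_\Psi\chi=0$, so $|\chi|$ is subharmonic. From $\xi_3^0=\gamma\chi^--\beta\chi^+$ we get $|\chi|\lesssim y^{1/2}B/|\beta|$. The mean value inequality with a small exponent improves this to $|\chi|\lesssim y^{1/2}$. This holds on bounded sets, and globally for the pair.

For the other data, $|\varphi|\approx\hat y^{-1}$ outside a compact set. Write $\chi=f\varphi+\chi'$ there, with $\chi'$ orthogonal to $\varphi$. Since $[\varphi,\chi']=\xi_3$, we have $|\chi'|+\hat y|\nabla\chi'|=o(\hat y^{1/2})$. Hence $|\partial_yf|+|\partial_{\bar z}f|=o(\hat y^{1/2})$. Integrate from $y=0$, where $f=0$, for large $|z|$, and use the Cauchy formula for the remaining $z$. This gives $|\chi|=o(|x|)$.

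In every case the Phragm\'en--Lindel\"of principle now shows that $\chi=0$.

\step{The three cases} The nullspace therefore injects into the space of classes $\psi^0$ modulo $\beta$ with $\alpha\psi^0\equiv0$. If $c\ne0$, then $\alpha$ is invertible modulo $\beta$ and this space is zero. For the pair, $\varphi$ vanishes above each knot, so $\tr\xi_3^2=2\psi^0(z_a)^2$ there, and decay forces $\psi^0(z_a)=0$. For the bubble the space is $\C z$.

The variation of the bubble in the direction $\dot w$ is $O(V_1^\sharp/y)$. We put it in gauge by solving an equation $\Delta_\Psi\chi=O(V_1^\sharp/y^2)$ as in Lemma \ref{moment}. The variation of the metric and this gauge transformation both vanish at the boundary, so $\psi=\dot w\,\partial_w\varphi$ and $\psi^0=\dot wz$. This proves the last assertions. \qed

Note that $k$ and $\rho k$ are in $L^2$. By the proof of Lemma \ref{moment}, the $w$-derivatives of $k$ obey the same bounds as $k$.

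\subsection{The far field}

Take $\ell=1$. Let $\Gamma$ be a line or a large round circle in the boundary, or a point in the case of a slice, and let $\rho$ here be the distance to $\Gamma$. A \emph{reference field} $\Psi_{\rm ref}$ on $\{\rho\ge R\}$ is a configuration with a parallel unit section $\sigma$ of the adjoint bundle and two further properties. For $y\le\rho/2$ it is the vacuum, with $\sigma=t_1$. For $y\ge\rho/2$ it has $F=O(\rho^{-2})$ and $\phi=\sigma\,dx_1+O(e^{-y})$. We write $\xi^\perp$ for the part of a field orthogonal to $\sigma$.

By \eqref{farmetric} and Lemma \ref{moment}, a static solution with total charge $m=\sum\epsilon_a$ has the form
\begin{equation}\label{farform}
\Psi=\Psi_{\rm ref}+\zeta_m\sigma+O(e^{-y/2}\rho^{-1})+O(\rho^{-1-\theta}).
\end{equation}
Here $\Psi_{\rm ref}$ has a dilation-invariant connection, $\zeta_m$ is homogeneous of degree $-1$, and both depend only on $m$.

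\begin{prop}\label{far}
There are absolute constants $\delta,C>0$ with the following property. Suppose $R$ is large and $\Psi=\Psi_{\rm ref}+\zeta$, where
\[
|\zeta|\le\delta\rho^{-1/2},\qquad|\zeta^\perp|\le\delta(\rho^{-1/2}e^{-y/4}+\rho^{-1}).
\]
Then $\|\xi\|_*\le C\|\LL\xi\|$ for $\xi$ supported in $\rho\ge R$. The same holds for $D$ on a slice.
\end{prop}

\pf Consider first the operator $D_y$ of the vacuum on the half-line, acting on fields that vanish at $0$ and have $\partial_y\xi,\xi^\perp\in L^2$. The norm $\|\partial_y\xi\|+\|\xi^\perp\|$ is controlled by $\|D_y\xi\|$ near both ends. So this holds everywhere modulo a finite-dimensional nullspace $\mathcal N$. Each $g\in\mathcal N$ converges at the rate $e^{-y/2}$ to a limit $g_\infty$ parallel to $\sigma$.

We claim that $g_\infty=0$ implies $g=0$. Follow the proof of Proposition \ref{kernel} with $z$ suppressed. As there, $g_0=0$. The component $g_1$ is $\D_2$-parallel and commutes with $\varphi$, so it is a constant multiple of $\varphi$, and vanishes by decay. Finally $g_j=\D_j\chi$ for $j=2,3$, where $|\chi|$ is convex, sublinear and zero at $y=0$. Thus $\chi=0$.

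Now let $\Psi=\Psi_{\rm ref}$, and put $I^2=\|\nabla'\xi\|^2+\|D_y\xi\|^2$. On each vertical line $D_y$ is the vacuum operator, up to a term exponentially small in $\rho$. We omit such terms, since they are absorbed by $\|\xi/\rho\|$ at the end. On each line let $g\in\mathcal N$ be the $L^2[1,2]$ projection of $\xi$. With $\kappa$ a cutoff to the cone $y\le\rho/2$, set
\[
\tilde\xi=\xi-\kappa\,(g-g_\infty).
\]
The one-dimensional estimate for $\xi-g$, together with $\|\nabla'g_\infty\|\lesssim\|\nabla'\xi\|$, gives $\|\nabla\tilde\xi\|+\|\tilde\xi^\perp\|\lesssim I$. The boundary value of $\tilde\xi$ is $g_\infty$.

Apply to $|\tilde\xi|$ the Sobolev inequality, Hardy's inequality in codimension three, and their trace versions. This bounds $\|\tilde\xi\|_*$, $\|\rho^{-1/2}e^{-y/4}\tilde\xi\|$, and the boundary norms $\|\rho^{-1/2}g_\infty\|$ and $\|g_\infty\|_{L^3}$, by $CI$. The bound on $\nabla'g_\infty$ controls $\|g_\infty\|_{L^6}$, and hence $\|g_\infty\|_{L^4}$. On a slice, the trace is in $L^4(\R^2)$ with gradient in $L^2$, and hence in $L^6$. By the claim, $|g-g_\infty|\lesssim e^{-y/2}|g_\infty|$. Therefore
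\begin{equation}\label{strong}
\|\xi\|_*+\|\rho^{-1/2}\xi^\perp\|+\|\rho^{-1/2}e^{-y/4}\xi\|\lesssim I .
\end{equation}

The last term of \eqref{weitz} is at most $C\|\xi^\perp/\rho\|^2\lesssim R^{-1}I^2$, so $I\lesssim\|\LL\xi\|$. Finally $|[\zeta,\xi]|\lesssim|\zeta||\xi^\perp|+|\zeta^\perp||\xi|$, and this is absorbed by \eqref{strong}. \qed

For each of our static solutions, $D$ is now coercive near the knots and near infinity. By \eqref{ell} and Rellich's lemma it has closed range, and by regularity its cokernel is its nullspace in $L^2$. Proposition \ref{kernel} then gives the following.

\begin{prop}\label{static}
For symmetry breaking data and for the pair, $D$ and $\LL$ are coercive and invertible. For the bubble,
\[
\|\xi\|_*\lesssim\|D\xi\|+|\langle\xi,k\rangle|,
\]
and the range of $D$ is the orthogonal complement of $\C k$.
\end{prop}

\section{Crossings}

\subsection{A family of almost static solutions}

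We now let two knots of opposite sign approach each other. Let $(\varphi,L_0)$ be symmetry breaking data for the remaining knots, none of which is at the origin. We call the corresponding solution the \emph{ambient} one. Dilate it so that $\ell=1/\ep$ and $c=i\ep/2$, with $\ep$ small.

For $w\in\C^*$, the line bundle
\begin{equation}\label{virtual}
L=(wz+\varphi)L_0
\end{equation}
has two further knots, at $\pm c/w$, with signs $\pm$. If $b_1$ spans $L_0$, then in the frame $v_1=(z+\varphi/w)b_1$, $v_2=-wb_1$ these data are $\varphi_{w,\lambda}$ with $\lambda=c^2/w^2$. This frame is valid on a disc of radius comparable to $\ell$.

We want the two strands to lie at prescribed points $\pm d$, where $d=ce^{i\vartheta}$, whatever the value of $w$. We therefore replace $\lambda$ by the function
\[
\lambda=\kappa d^2+(1-\kappa)c^2/w^2 ,
\]
where $\kappa$ is a fixed cutoff function of $|w||x|^2$, with small support and equal to $1$ near the origin. We also add to $\D_1$ and $\D_2$ the multiples of $\e_0\,d\lambda/(z^2-\lambda)$ that keep the canonical frame parallel, multiplied by a fixed angular cutoff equal to $1$ near the boundary.

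The new operators commute outside a half-annulus of unit size, and on it
\begin{equation}\label{E}
E=(w^2d^2-c^2)\,\EE_\ep(w,\vartheta),\qquad \tr\bigl(\varphi\,(\EE_\ep)_1\bigr)=\partial_y\kappa .
\end{equation}
The second formula follows from $\tr(\varphi E_1)=\frac12\partial_y\tr\varphi^2$. Near the boundary $\varphi=\e_-+w^2\lambda\e_+$ in the canonical frame, so $\EE_\ep=O(y)$.

There are now three scales: $\ep$, $1$ and $\ell$. At these scales the operators converge as $\ep\to0$ to the pair, the bubble and the ambient data. At each scale we use the approximate metric of the limit, keeping its matrices and inserting the frames of the present operators. In the two necks between the scales these prescriptions agree: they are the transplants of $\Psi^2$ and $\Psi^0$, with
\[
b=\ep^2\rho^{-2}+\rho^2\qquad\text{and}\qquad b=\rho^{-2}+\ep^2\rho^2 .
\]
At infinity we use \eqref{farmetric} for \eqref{virtual}. Lemma \ref{moment} applies with $V=V_\ep+V_1+V_\ell$, uniformly in $\ep$ and for $w$ in a compact set.

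The parameter $\vartheta$ has scale $\ep$, since it enters only at that scale and through the term $\ep^2\rho^{-2}$. The parameter $w$ has scale $1$. Indeed, it enters through the terms $\rho^2$ and $\rho^{-2}$, and beyond $\rho=\ell$ through the points $\pm c/w$ in \eqref{farmetric}. There its derivatives contribute $O(\ep\rho^{-2})$ to the fields and $O(\ep\rho^{-3}e^{-y/2\ell})$ to $M$.

We obtain slice configurations $\Psi(w,\vartheta)$ with $M=0$ and the following properties.
\begin{enumerate}
\item[(a)] For fixed $R$, they differ by $o(\rho^{-1})$ from the pair on $|x|\le\ep^{1/3}$, from the bubble on $\ep^{2/3}\le|x|\le\ep^{-2/3}$, and from the ambient solution on $\ep^{-1/3}\le|x|\le R\ell$. In units of $\ell$, \eqref{farform} holds uniformly.
\item[(b)] Their $w$-derivatives are $O(V_1^\sharp/\hat y)$ and converge in $L^2$ to those of the bubble. Derivatives involving $\vartheta$ have $L^2$ norm $O(\ep^{1/2})$.
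\item[(c)] $\EE_\ep$ converges in $L^2$, with its $w$-derivatives, to a limit $\EE(w)$ independent of $\vartheta$.
\item[(d)] At $w=\pm e^{-i\vartheta}$ they are the static solutions in which the knot at $d$ has sign $\pm$.
\end{enumerate}
Convergence at each scale follows from the uniform bounds and the uniqueness in Lemma \ref{moment}. Deep in the necks $V$ is small, so all the fields concerned are close to the same homogeneous model. This gives (a) and (c), and dominated convergence gives (b). In the situation of (d), $\lambda$ is constant and nothing has been modified, so uniqueness applies again.

\subsection{The reduced equation}

The component of $E$ along the cokernel at the bubble is measured by the bilinear pairing $(k,E)=\int\sum\tr(k_jE_j)$.

\begin{lemma}\label{pairing}
There is a constant $C_1\neq0$ such that $(k,\EE(w))=C_1/w^2$.
\end{lemma}

\pf For $\mu\in\C^*$, pull back by $(z,y)\mapsto(\mu z,|\mu|y)$, treating $\varphi\,dz$ as a one-form. This multiplies both $w$ and $\varphi^2$ by $\mu^2$. It preserves the cutoff functions and the pairing. Since $k$ and $\EE$ are the responses to unit variations of $w$ and of $\varphi^2$, the function $(k,\EE)$ is multiplied by $\mu^{-4}$ when $w$ is multiplied by $\mu^2$.

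Suppose that $C_1=0$. By Proposition \ref{static}, $\EE=D\xi$ for some $\xi\in\HH$. The Jacobi identity gives $\sum\D_j\EE_j=0$, so $\xi_0=0$ as before. Hence $\EE_1=\D_2\xi_3-\D_3\xi_2$, and \eqref{E} becomes
\[
\partial_y\tr(\varphi\xi_3)=\partial_y\kappa .
\]
On the axis $z=0$ we have $|\xi|\lesssim y^{-1/2}$ and $|\varphi|=|w^2\e_+|\lesssim\min(y^3,y^{-1})$. So $\tr(\varphi\xi_3)$ vanishes at both ends of the axis, whereas $\kappa$ goes from $1$ to $0$. This is a contradiction. \qed

Let $w$ and $\vartheta$ be functions of $\tau=\ep^2s$, and let $\Psi[w]$ be the resulting four-dimensional configuration. The strands move with speed $O(\ep^3)$, so \eqref{tilt} is $O(\ep^{5/2})$. By \eqref{cx}, \eqref{E}, Proposition \ref{kernel} and Lemma \ref{pairing}, the component of $\ep^{-2}\KW(\Psi[w])$ along $\C k$ tends to zero precisely when
\begin{equation}\label{ode}
\|k(w)\|^2\,\frac{dw}{d\tau}=\overline{\partial_wW},\qquad W=C_2\bigl(e^{2i\vartheta}w+w^{-1}\bigr).
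\end{equation}
Here $C_2\ne0$ is a universal constant, whose value we shall not need.

In terms of $u=we^{i\vartheta}$ we have $W=C_2e^{i\vartheta}(u+u^{-1})$, with nondegenerate critical points $u=\pm1$. For fixed $\vartheta$ the flow increases $\operatorname{Re}W$ and preserves $\operatorname{Im}W$. We call the two angles at which $C_2e^{i\vartheta}$ is real the \emph{walls}. On a wall, the two halves of the circle $|u|=1$ are flow lines. They run from $-1$ to $1$ on one wall, and from $1$ to $-1$ on the other.

\begin{lemma}\label{traj}
For either wall and either direction of crossing it, there is a smooth monotone function $\vartheta(\tau)$, constant for large $|\tau|$ and close to the wall, for which \eqref{ode} has the following four solutions. Two of them stay near $u=1$ and near $u=-1$. The other two follow the two half-circles. All four converge to critical points as $\tau\to\pm\infty$, and their linearizations $H^1(\R)\to L^2(\R)$ are invertible.
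\end{lemma}

\pf After rotating $w$ and shifting $\vartheta$, we may assume that $C_2>0$ and that the wall is $\vartheta=0$. First let $\vartheta$ jump from $-a$ to $a$ at $\tau=0$, with $|a|$ small. Solutions are then the intersections of unstable curves for $\vartheta=-a$ with stable curves for $\vartheta=a$, and invertibility means transversality. There is one transverse intersection near each critical point.

Write $w=e^{\varrho+i\psi}$. To first order, $\operatorname{Im}W=2C_2(\varrho\sin\psi+\vartheta\cos\psi)$. The unstable curve of $u=-1$ and the stable curve of $u=1$ are therefore given, away from $w=\pm1$, by
\[
\varrho\sin\psi=a(1+\cos\psi)+O(a^2),\qquad\varrho\sin\psi=a(1-\cos\psi)+O(a^2).
\]
They meet transversally near $\psi=\pm\pi/2$. By the implicit function theorem, the four solutions persist when the jump is smoothed over a short interval. \qed

\subsection{Exact solutions}

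\begin{prop}\label{crossing}
Let $w_0$ be one of the four solutions in Lemma \ref{traj}. For small $\ep$ there is a solution $\Psi[w]+\xi$ of the KW equations, where $\|w-w_0\|_{H^1(d\tau)}=o(1)$ and $\|\xi\|_\HH=O(\ep)$. It has $\phi_y=0$, and its linearization $\LL:\HH\to L^2$ is surjective. For the same motion of the strands, there is also such a solution, close to the static family, when their signs are equal.
\end{prop}

\pf Let $w$ range over a small $H^1$ neighborhood of $w_0$. The $w$-derivatives of $\Psi$ are bounded by $C/\rho$, so the space $\HH$ does not depend on $w$. Let $\tilde k$ be $k$ cut off to $\ep^{1/6}\le|x|\le\ep^{-1/6}$, and let $\Pi$ be the orthogonal projection onto $\C\tilde k$ in each slice.

\step{The linear estimate} We claim that, uniformly in $\ep$ and $w$,
\begin{equation}\label{lin}
\Pi\xi=0\quad\Longrightarrow\quad\|\xi\|_\HH\lesssim\|(1-\Pi)\LL\xi\|,\qquad\|\Pi\LL\xi\|=o(1)\|\xi\|_\HH .
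\end{equation}

Patch over the three zones in (a) and the far field, with $R$ large but fixed. Cut the three zones into $s$-intervals of length $R^2\ell$. On such an interval $\tau$ changes by $R^2\ep$, so $w$ and $\vartheta$ change by $o(1)$. Each piece is thus a small perturbation of a static solution, and Propositions \ref{static} and \ref{far} apply. In the middle zone, the extra term $\langle\xi,k\rangle$ is controlled by $\Pi\xi$ up to $o(1)\|\xi/\rho\|$, because $\|\rho(k-\tilde k)\|\to0$. This gives
\[
\|\xi\|_\HH\lesssim\|\LL\xi\|+\|\Pi\xi\| .
\]

The plane $\C\tilde k$ is invariant under $\gamma_s$. So if $\Pi\xi=0$, then on each slice
\[
\langle\LL\xi,\tilde k\rangle=\langle\xi,D\tilde k\rangle-\langle\gamma_s\xi,\partial_s\tilde k\rangle .
\]
By (a), $\|\rho D\tilde k\|=o(1)$, which bounds the first term. For the second, $\|\partial_sw\|_{L^2(ds)}=O(\ep)$ and $\partial_w\tilde k$ is bounded in $L^{3/2}$. By \eqref{ell} and the trace inequality, the $L^3$ norm of $\xi$ on $|x|\le\ell$ is at most $C\|\xi\|_\HH$ in every slice. This proves \eqref{lin}.

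The map $(1-\Pi)\LL:\ker\Pi\to(1-\Pi)L^2$ is also surjective. By continuity it is enough to check this for smooth $w$. If $\eta\in(1-\Pi)L^2$ is orthogonal to the range, then $\LL\eta$ lies in $\C\tilde k$ on each slice. The formula just used shows that $\LL\eta\in L^2$. By regularity $\eta\in\HH$, and \eqref{lin} gives $\eta=0$.

\step{The nonlinear equation} On each slice, (b), \eqref{E} and \eqref{tilt} give
\[
\|\KW(\Psi[w])\|\lesssim\ep^2\bigl(|\dot w|+|u^2-1|+\mathbf 1_{\mathcal I}\bigr),
\]
where $\mathcal I$ is the bounded $\tau$-interval on which $\vartheta$ varies. The total $L^2$ norm is therefore $O(\ep)$. Since $\|\mathcal Q(\xi)\|\lesssim\|\xi\|_{L^4}^2$, the contraction principle solves the $(1-\Pi)$ component of \eqref{nonlin} with $\Pi\xi=0$. The solution $\xi(w)$ and its derivative in $w$ are $O(\ep)$.

In the $\Pi$ component, $\Pi\LL\xi+\Pi\mathcal Q(\xi)$ is $o(\ep)$ in $L^2(ds)$ by \eqref{lin}. Its derivative in $w$ is also $o(\ep)$, since the bounds on $D\tilde k$ and $\partial_s\tilde k$ persist under differentiation, by (b). Divide by $\ep^2$ and pass to the variable $\tau$. The remaining equation is then \eqref{ode}, up to a map $H^1\to L^2$ that tends to zero in $C^1$. Lemma \ref{traj} and the implicit function theorem give a solution.

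For any solution of the KW equations on flat space, $\Delta_\Psi\phi_y=0$. Extended by zero, $|\phi_y|$ is subharmonic and in $L^4$, so $\phi_y=0$.

\step{Surjectivity} The linearization at the solution is coercive near the knots, in the far field, and for large $|s|$. Its range is therefore closed. An element $\eta$ of the cokernel lies in $\HH$ and satisfies $\LL\eta=0$. Its $\phi_y$ component is annihilated by $\Delta_\Psi$, and so vanishes. This is the component paired with the gauge condition, so $\eta$ is orthogonal to the range of $d\,\KW$ alone.

The construction shows that the derivative of $(w,\xi)\mapsto\KW(\Psi[w]+\xi)$ is onto. The variations of $\Psi[w]$ lie in $\HH$, by (b). Thus $d\,\KW$ is onto, and $\eta=0$.

\step{Equal signs} Use the static solutions in which $P$ or $Q$ contains the factor $z^2-d^2$. There are only two scales, $\ep$ and $\ell$. The limits are the pair, and symmetry breaking data with a knot of weight two. They are joined by a neck modeled on $\Psi^2$, with $b=\ep^2\rho^{-2}+\rho/\ell$. Both limits are coercive, and the argument above applies with $\Pi=0$. \qed

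\section{Closed Braids on the Boundary of $\R^4_+$}\label{closed}

We return to units in which $\ell=1$, and prove parts (i) and (ii) of Theorem \ref{main}.

\step{The link} Place $n$ points on a line in $\C$ whose direction is that of $ce^{i\vartheta}$, with $C_2e^{i\vartheta}$ imaginary. For each letter of the braid word, bring two adjacent points close together, rotate them about their midpoint by $\pm\pi$, and move them apart again.

Each rotation crosses exactly one wall, and the two senses of rotation cross different walls. So the half-circle trajectories start from one assignment of opposite signs at positive crossings, and from the other at negative crossings. Call left the end of the line for which the first assignment is $(+-)$. Along a half-circle the two strands exchange their signs. The solutions of Proposition \ref{crossing} now correspond exactly to the entries of the table in the introduction.

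Fix $\ep$ so small that Proposition \ref{crossing} holds in the finitely many cases that occur. This fixes the separation of the two points, and their motion on a bounded interval at each wall. On both sides of that interval, keep all the points at rest for a length proportional to a large number $\Lambda$. Slow down the rest of the motion in proportion to $\Lambda$, so that the total length is $2\pi\Lambda$.

Finally, wrap the braid around a circle $\Gamma$ of radius $\Lambda$ in a plane $x_1=\mathrm{const}$. We use cylindrical coordinates with angle $s/\Lambda$ and radius $\Lambda\pm x_2$; the sign will be chosen in Section 7. The resulting link $K$ is the closure of the braid, and does not depend on a state.

\step{The approximate solution} Fix a state and a small number $\delta$. In each crossing solution, replace $\xi$ by a smooth compactly supported field with no $\phi_y$ component, and replace $w$ by a smooth function that is constant for large $|s|$. We can do this so that the solution changes by less than $\delta$ in $\HH$. Between the crossings, use the static solutions with the signs given by the state. They form a compact family, traversed at speed $O(\Lambda^{-1})$, and their parameter derivatives are in $L^2$. By \eqref{tilt}, this periodic configuration has $\|\KW\|\lesssim\delta+\Lambda^{-1/2}$.

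Bend it around $\Gamma$ by the operation of Section \ref{moving}. Take for $G$ the cylindrical coordinate map and for $R$ the rotation about the $x_1$-axis. Near the strands, modify both by $O(\Lambda^{-1})$ so that normal planes are mapped isometrically to normal planes. By \eqref{transport} and \eqref{horiz}, this adds an error of norm $O(\Lambda^{-1/2})$ within any fixed distance of $\Gamma$.

In the far field only $\mathsf n(\partial_1)$ is needed, and we take it to be $\sigma$. The vacuum is invariant under rotation about the $x_1$-axis, combined with the gauge rotation generated by $\sigma$. Hence $\Psi_{\rm ref}$ is mapped to a reference field near $\Gamma$. Extend the line bundle $\sigma^\perp$, with its trivialization near the boundary, over the rest of the half-space. This is possible because $H^2(\R^4_+\setminus\Gamma,\R^3\setminus\Gamma)\cong\mathbb Z$ is detected on a small hemisphere around $\Gamma$. Extend the connection as well, by a choice that is fixed in the coordinates rescaled by $\Lambda$, so that $\Psi_{\rm ref}$ is the vacuum outside a compact set. Then cut off $\zeta=\Psi-\Psi_{\rm ref}$ at $\rho\approx\Lambda/4$.

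In the far field, the errors from bending and cutting off are of four kinds: $\KW(\Psi_{\rm ref})$ and $\mathcal Q(\zeta)$ where $\rho\gtrsim\Lambda$; terms $\Lambda^{-1}\zeta$; and terms $\rho\Lambda^{-1}\nabla_s\Psi$. Insert \eqref{farform}. The remainders there contribute $o(1)$ in $L^2$ as $\Lambda\to\infty$. So does $\mathcal Q(\zeta)$, since $|\mathcal Q(\zeta)|\lesssim|\zeta||\zeta^\perp|$. So does the last term, since $\nabla_s\Psi$ is $O(\rho^{-1-\theta})$ on a set of bounded length and $O(\Lambda^{-1}\rho^{-1-\theta})$ elsewhere. What is left has the form
\[
\Lambda^{-2}e(\,\cdot\,/\Lambda)\,\sigma ,
\]
where $e\in L^2(\R^4_+)$ depends only on $m$. Its norm does not tend to zero, and we must remove it separately.

\step{The abelian correction} The abelian KW operator has constant coefficients. It is compatible with the reflection in $y=0$ under which $A_y$ and the tangential part of $\phi$ are even, and the other components are odd. With its gauge condition, it is an isomorphism from the homogeneous Sobolev space $\dot H^1(\R^4)$ to $L^2$. A circle has zero capacity in $\R^4$. There is therefore a smooth field $f$ with this parity, compactly supported away from the unit circle $\Gamma/\Lambda$, whose image is within $\delta$ of $-e$.

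The boundary value $f_0$ of $f$ has only an $A_y$ component and tangential $\phi$ components. For each such value there is a solution $Z(y)f_0$ of the linearized equations at the vacuum, depending only on $y$, which is $O(y)$ at $0$ and equals $f_0\sigma+O(e^{-y/2})$ at infinity. For $A_y$, take the infinitesimal gauge transformation generated by $yt_1$, cut off near $y=0$. For $\phi_1$, differentiate the vacuum with respect to $\ell$. For the other two components, rotate the one-form indices of \eqref{vac}, and undo the rotation of the pole by a gauge transformation supported near $y=0$.

Add to the configuration the field
\[
\Lambda^{-1}\bigl((f-f_0)\sigma+Z(y)f_0\bigr),
\]
where $f$ and $f_0$ are evaluated in the rescaled coordinates and $Z-\sigma$ is cut off to $y\le\rho/2$. Apart from the intended term, this produces errors bounded by $\Lambda^{-2}e^{-y/2}+\Lambda^{-2-\theta}$ on a set of diameter $O(\Lambda)$. These are $o(1)$ in $L^2$. We have obtained a configuration $\Psi_{\rm app}$ with
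\[
\|\KW(\Psi_{\rm app})\|\le C\delta+o(1)\qquad\text{as }\Lambda\to\infty .
\]
The added field satisfies the hypotheses of Proposition \ref{far} for large $\Lambda$.

\step{A uniform right inverse} First carry out the same construction for the trivial braid, with the same total charge. By patching Propositions \ref{far} and \ref{static}, its linearization is coercive uniformly in $\Lambda$. It therefore has a uniformly bounded inverse $P_\infty$.

Now choose $1\ll R_0\ll R_1\ll R_2\ll R_3$, independently of $\delta$ and $\Lambda$. Split $\eta\in L^2$ into its restriction $\eta_\infty$ to $\rho\ge R_1$, and its restrictions $\eta_j$ to segments of length about $R_3$ of the tube $\rho\le R_1$. Choose cutoffs $\kappa_\infty$ and $\kappa_j$ equal to $1$ on these sets, with $\rho|\nabla\kappa|$ small. We take $\kappa_\infty$ supported in $\rho\ge R_0$, and $\kappa_j$ in a segment of length $3R_3$ of the tube $\rho\le R_2$.

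On the support of $\kappa_\infty$, the configuration differs from that of the trivial braid by $O(\rho^{-1-\theta})$ and by a term that is small in $L^4$. On the support of $\kappa_j$, for small $\delta$ and large $\Lambda$, it is a small perturbation of a static solution or of an exact crossing solution. These have right inverses $P_j$ with a common bound. Hence
\[
P\eta=\kappa_\infty P_\infty\eta_\infty+\sum_j\kappa_jP_j\eta_j
\]
satisfies $\|P\eta\|_*\le C\|\eta\|$ and $\|\LL P\eta-\eta\|\le\frac12\|\eta\|$. So $\LL$ has a right inverse whose norm is bounded independently of $\delta$ and of large $\Lambda$.

Choose $\delta$ small and then $\Lambda$ large. The contraction principle solves \eqref{nonlin} with $\|\xi\|_\HH\lesssim\delta$. We put $\Psi_{\mathfrak s}=\Psi_{\rm app}+\xi$. Its linearization is a small perturbation of $\LL$, which proves (ii).

\step{The boundary conditions} The configuration $\Psi_{\rm app}$ differs from the models by $O(y^{\theta-1})$, and it is the vacuum outside a compact set. Since $\xi\in L^4$, interior estimates show that $\xi$ is smooth and that $\hat y|\xi|\to0$ at infinity.

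Let $B_r$ be a small half-ball centered on the boundary, and let
\[
I(r)=\int_{B_r}|\nabla\xi|^2+y^{-2}|\xi|^2 .
\]
Near the boundary $|\KW(\Psi_{\rm app})|\lesssim y^{\theta-2}(y/\hat\rho)^{3/4}$, and its square has integral $O(r^{2\theta})$ over $B_r$. Apply the coercivity of the model to $\xi$ cut off in $B_{2r}$. The quadratic term can be absorbed, because $\|\xi\|_{L^4}$ is small. This gives
\[
I(r)\le C\bigl(I(2r)-I(r)\bigr)+Cr^{2\theta}.
\]
Iterating, $I(r)\lesssim r^{2\delta'}$ for some $\delta'>0$. Interior estimates on balls of radius $y/2$ then give $|\xi|\lesssim y^{-1+\delta'}$, as required.

\step{Inequivalence} As $\delta\to0$ and $\Lambda\to\infty$, the solutions converge locally, after rigid motions, to the static and crossing solutions from which they were built. A gauge equivalence would pass to these limits.

A static solution determines its data, since $L$ is the line of $\D_2$-parallel sections that decay at $y=0$. So it determines the signs of its knots, and a bubble determines $w$. For small $\ep$, the two half-circle solutions are close at $s=0$ to bubbles with different values of $w$, and are therefore inequivalent. Any two states differ either in a sign or in the choice of a half-circle. This proves (i).

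\section{The Instanton Number}

Choose a unit vector field $T$ on $\R^3$ that is tangent to $K$, and is constant outside a compact set, with $0<T\cdot\partial_1<1$ there. The boundary conditions imply that $\phi(T)$ has no zeros on the boundary of a large box whose bottom face is close to $y=0$. In a trivialization over the box, $\phi(T)/|\phi(T)|$ is thus a map $S^3\to S^2$.

Its Hopf invariant is the instanton number, up to a constant depending only on $K$ and $T$. Indeed, the boundary conditions identify the bundles of two solutions over this three-sphere in a way that matches the two sections up to homotopy. The difference of the instanton numbers is the degree of that identification. A gauge transformation of degree $k$ changes the Hopf invariant by $k$; we use this to fix the overall sign convention.

We may compute with $\Psi_{\rm app}$, since $\hat y|\xi|\to0$ at the boundary and at infinity. In a tube of large fixed radius around $\Gamma$, take $T$ to be the image of $\partial_s$ under the rotations $R$ used in the construction. Then $\phi(T)$ is the slice field $\phi_s$. Identify the unit sphere of the adjoint bundle with the projective line of $\C^2$. On the bottom face, the section $\phi_s/|\phi_s|$ is close to $L$, because $L$ is an eigenline of $\phi_s$ in the models.

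We next define two disjoint sections $\mathsf l_\pm$ of the sphere bundle over the whole box. In the tube they are the eigenlines of $\varphi=c\,\e_0$. At a crossing we use the unmodified data \eqref{virtual}; the modification of $\lambda$ changed neither the bundle nor $L$. Outside the tube the two sections are $\pm\sigma$.

These definitions can be joined across the wall of the tube. There, up to a homotopy that keeps $L$ away from the eigenlines, the fields are those of the reference field. Away from the boundary, the eigenlines are exponentially close to $\pm\sigma$. Near the boundary the field is the vacuum, in which $L$ is the direction $t_s$. The eigenlines lie on the great circle through $t_s$ and $\sigma$, on opposite sides of $t_s$. Moving them along this circle to $\pm\sigma$ never meets $L$.

The Hopf invariant is now the linking number of the two curves on which $\phi(T)/|\phi(T)|$ equals $\mathsf l_+$ and $\mathsf l_-$. Both lie in the bottom face. Outside the tube they are the curves $Z_\pm=\{T=\pm\partial_1\}$, which do not depend on the state. Inside the tube they are the closed braids $C_\pm$ traced by the zeros of $Q$ and of $P$. Since $P/Q$ is meromorphic, these two are oriented in the same direction around $\Gamma$. If $C_\pm$ has $n_\pm$ strands, the Hopf invariant is
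\[
\lk(C_+,C_-)+n_+\lk(\Gamma,Z_-)+n_-\lk(\Gamma,Z_+)+\lk(Z_+,Z_-).
\]

The vector $T$ turns once about $\partial_1$ along $\Gamma$, so $\lk(\Gamma,Z_-)-\lk(\Gamma,Z_+)=\pm1$. The sign is reversed if the braid is bent to the other side, and we choose the side for which it is $+1$. As $n_++n_-=n$ and $n_+-n_-=m$, the instanton number is
\begin{equation}\label{inst}
\lk(C_+,C_-)+\frac m2+\mathrm{const}.
\end{equation}

It remains to find the contribution of each crossing to $\lk(C_+,C_-)$. If the two signs are equal, it is zero. If they are opposite, the two zeros are at $\pm c/w=\pm d/u$. At a positive crossing $d$ makes half a positive turn. If $u$ stays near $1$ or near $-1$, the zeros make half a turn as well, and the contribution is $\frac12$. If $u$ follows one of the half-circles, its argument changes by $\pi$ or by $-\pi$. The zeros then make no turn or one full turn, and the contribution is $0$ or $1$. At a negative crossing the corresponding numbers are $-\frac12$, $0$ and $-1$.

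These are the exponents of $q$ in the table. Hence \eqref{inst} equals $N(\mathfrak s)$ up to a constant. This proves (iii) and completes the proof of Theorem \ref{main}.

\end{document}
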